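\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\1}{\mathbf 1}
\newcommand{\M}{\mathrm M}
\newcommand{\HH}{\mathcal H}
\newcommand{\TT}{\mathbf T}
\newcommand{\CC}{\mathbf C}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dens}{dens}
\DeclareMathOperator{\mass}{mass}
\DeclareMathOperator{\SO}{SO}

\title[Singular integrals along codimension one subspaces]{Singular integrals along codimension one subspaces: all exponents and optimal regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider H\"ormander--Mihlin multipliers acting along a non-degenerate hyperplane of $\R^n$ that varies measurably with the first $n-1$ coordinates. We prove that these operators are bounded on $L^p(\R^n)$ for every $1<p<\infty$ and $n\ge2$, with no restriction on the Fourier support of the function. The multiplier may change with the hyperplane, provided that the modulus of continuity $\Omega$ of this dependence satisfies $\int_0\Omega(t)\,t^{-1}(\log\frac1t)^{-1/2}\,dt<\infty$. This condition is also necessary. The earlier theorem required $p>3/2$, a conical frequency cutoff, and $\Omega(t)\lesssim1/\log\frac1t$.
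\end{abstract}

\maketitle

\section{Introduction}

This paper concerns singular integrals along a field of hyperplanes in $\R^n$ which is constant on vertical lines. Fl\'orez-Amatriain \cite{FA}, extending the planar theorem of Bateman and Thiele \cite{BT}, proved $L^p$-bounds for them when $p>3/2$. We obtain the whole range of exponents, remove the frequency cutoff of \cite{FA}, and determine how regularly the multiplier has to depend on the hyperplane.

\subsection{Definitions and main results}

Let $n\ge2$ and $d=n-1$, and write $z=(x,y)\in\R^d\times\R$. An oriented hyperplane $\sigma$ has unit normal $v_\sigma$ and orthogonal projection $\Pi_\sigma$. Put $\dist(\sigma,\sigma')=|v_\sigma-v_{\sigma'}|/\sqrt2$ and, for $0<\varepsilon<1$,
\[
\Sigma_{1-\varepsilon}=\{\sigma:|v_\sigma-e_n|<\sqrt2(1-\varepsilon)\},\qquad
\|m\|_{\mathcal M_A}=\sup_{|\alpha|\le A}\ \sup_{\xi\in\R^d\setminus0}|\xi|^{|\alpha|}|\partial^\alpha m(\xi)|.
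\]
Let $\Omega\ge0$ be nondecreasing. We consider families $\mathscr M=\{m_\sigma:\sigma\in\Sigma\}$, indexed by a set $\Sigma\subset\Sigma_{1-\varepsilon}$, such that
\begin{equation}\label{fam}
\|m_\sigma\|_{\mathcal M_A}\le1,\qquad\|m_\sigma-m_{\sigma'}\|_{\mathcal M_A}\le\Omega(\dist(\sigma,\sigma')).
\end{equation}
For a measurable map $\sigma:\R^d\to\Sigma$ and a Schwartz function $f$, let
\[
T_{\mathscr M,\sigma(\cdot)}f(z)=\sup_V\Big|\int_{\R^n}m_{\sigma(x)}(V\Pi_{\sigma(x)}\zeta)\widehat f(\zeta)e^{2\pi iz\cdot\zeta}\,d\zeta\Big|,
\]
where $V$ ranges over the rotations with $Vv_{\sigma(x)}=e_n$.

Theorem 1 of \cite{FA} bounds this operator on $L^p$, $3/2<p<\infty$, after composition with a smooth Fourier cutoff to a cone around $e_n$. It assumes \eqref{fam} for all hyperplanes, with $A=A(n,p)$ and $\Omega(t)=1/\log(e+1/t)$. Our main result is the following.

\begin{theorem}\label{main}
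Let $n\ge2$, $0<\varepsilon<1$ and $1<p<\infty$. There is $A=A(n,p)$ such that, if $\mathscr M$ satisfies \eqref{fam} and
\begin{equation}\label{dudley}
\int_0^{1/2}\frac{\Omega(t)}{t\sqrt{\log(1/t)}}\,dt<\infty,
\end{equation}
then for every measurable $\sigma:\R^d\to\Sigma$,
\[
\|T_{\mathscr M,\sigma(\cdot)}f\|_{L^p(\R^n)}\lesssim_{n,p,\varepsilon,\Omega}\|f\|_{L^p(\R^n)}.
\]
\end{theorem}

The exponents $1$ and $\infty$ fail already for constant $\sigma$, and \cite[Section 6]{FA} shows that $\varepsilon>0$ is needed. Condition \eqref{dudley} is optimal as well.

\begin{theorem}\label{sharp}
Suppose that \eqref{dudley} fails. For every $n$, $\varepsilon$ and $A$ there are a set $\Sigma\subset\Sigma_{1-\varepsilon}$, a family satisfying \eqref{fam}, and a measurable $\sigma:\R^d\to\Sigma$ such that $T_{\mathscr M,\sigma(\cdot)}$ is unbounded on $L^p(\R^n)$ for all $1<p<\infty$.
\end{theorem}

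Thus $\Omega(t)=\log^{-\alpha}(e+1/t)$ is allowed in Theorem \ref{main} exactly when $\alpha>1/2$. Theorem \ref{sharp} makes no claim about the operator with the conical cutoff.

The range $p\le3/2$ rests on a maximal estimate. Given a measurable $u:\R^d\to\R^d$ and $r,\tau\in2^\Z$, define a plate and its density by
\begin{align*}
R_{r,\tau}(z)&=\{(x',y'):|x'-x|<r,\ |y'-y-u(x)\cdot(x'-x)|<\tau\},\\
\dens(x,r,\tau)&=\frac{|\{x':|x'-x|<r,\ |u(x')-u(x)|\le\tau/r\}|}{|\{x':|x'-x|<r\}|}.
\end{align*}
Let $\mathcal K_\delta f(z)$ be the supremum of the averages of $|f|$ over the plates $R_{r,\tau}(z)$ with $\dens(x,r,\tau)\ge\delta$.

\begin{theorem}\label{max}
For $1<p\le\infty$, $\gamma>0$ and $0<\delta\le1$, we have $\|\mathcal K_\delta f\|_p\lesssim_{n,p,\gamma}\delta^{-\gamma}\|f\|_p$.
\end{theorem}

\subsection{What is new, and the methods}

The exponent $3/2$ in \cite{BT,FA} comes from a covering lemma of Lacey and Li \cite{LL2}. That lemma is a weak $L^2$ bound, with constant $\delta^{-1/2}$, for the uncentred version of $\mathcal K_\delta$. We use the centred operator instead, and show that its norm grows more slowly than any power of $1/\delta$ for all $p>1$.

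For this we decompose the adjoint of $\mathcal K_\delta$ in the vertical frequency and group the tiles into clusters of almost constant density. A martingale identity, familiar from the dual form of Doob's inequality, produces two quadratic forms. In each of them the sum over frequencies telescopes to a difference of positive kernels, one of which can be discarded. The exponent is then lowered by an iteration in the manner of Nagel, Stein and Wainger \cite{NSW}.

The single band argument uses the mass and trees of Fefferman \cite{Fe} and Lacey--Thiele \cite{LT}, and the passage through major subsets is that of \cite{BT}. The cutoff is removed, and \eqref{dudley} is reached, by Dudley's chaining \cite{Du}. Apart from classical Calder\'on--Zygmund and Littlewood--Paley theory we quote two results. One is the case $p\ge2$ of \cite[Theorem 1]{FA}, in the form \eqref{FA} below. The other is the theorem of Grafakos, Honz\'ik and Seeger \cite{GHS}: if $a_1,\dots,a_N$ satisfy uniform Mihlin estimates of sufficiently high order on $\R^n$, then
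\begin{equation}\label{GHS}
\Big\|\max_{i\le N}|(a_i\widehat f)^\vee|\Big\|_p\lesssim\sqrt{\log(N+1)}\,\|f\|_p,\qquad1<p<\infty.
\end{equation}

\subsection{Earlier and related work}

For the planar Hilbert transform, single annulus bounds are due to Lacey and Li \cite{LL1} for $p>2$, and to Bateman \cite{B2} for $p>1$ and one-variable fields. Bateman and Thiele \cite{BT} summed the annuli for $p>3/2$; see also \cite{DGTZ}. The codimension one operators and the logarithmic condition were introduced in \cite{BDPR}. For planar rectangles of one fixed width, maximal estimates for all $p>1$ are in \cite{B1}.

For planar Lipschitz fields, an $L^2$ bound for the Hilbert transform has recently appeared in \cite{OA}, and Zygmund's conjecture is the subject of \cite{Lo}. Neither is used here. We refer to \cite{DP} for a survey.

\subsection{Organization and notation}

Section \ref{S2} reduces Theorem \ref{main} to a vector-valued estimate for a model operator. Section \ref{S3} proves a localized single band bound, and Section \ref{S4} proves Theorem \ref{max}. The two are combined in Section \ref{S5}. Section \ref{S6} proves Theorem \ref{sharp}.

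A dyadic cube $I$ has side $\ell(I)=2^{s(I)}$ and parent $\widehat I$, and $I_s(x)$ is the dyadic cube of side $2^s$ containing $x$. The average over $I$ is $\av f_I$. We write $\M$ for the Hardy--Littlewood maximal operator and $\M_y$ for its version in the variable $y$. A constant $C$ in an exponent depends only on $n$.

\section{Reduction to a model operator}\label{S2}

\subsection{Slopes and kernels}

A hyperplane in $\Sigma_{1-\varepsilon}$ is a graph $\{(t,u\cdot t):t\in\R^d\}$ with $|u|\lesssim_\varepsilon1$. The maps $V\Pi_\sigma$ are precisely
\[
(\xi,\eta)\mapsto WL_u(\xi+\eta u),\qquad L_u=(\mathrm{Id}+u\otimes u)^{-1/2},\quad W\in\SO(d).
\]
Sobolev embedding on $\SO(d)$ bounds the supremum over $W$ by integrals of finitely many derivatives in $W$. At the cost of $O_n(1)$ derivatives, it therefore suffices to bound the linear operator with symbol $m_{u(x)}(\xi+\eta u(x))$, where $u(\cdot)$ is bounded and
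\[
\|m_u\|_{\mathcal M_A}\lesssim1,\qquad\|m_u-m_{u'}\|_{\mathcal M_A}\lesssim\Omega(|u-u'|)+|u-u'|.
\]

Call $K=(K_s)_{s\in\Z}$ a \emph{kernel of order $B$} if $K_s$ is supported in $\{|t|\le2^s\}\subset\R^d$, has integral zero, and satisfies $|\partial^\alpha K_s|\le2^{-s(d+|\alpha|)}$ for $|\alpha|\le B$.

If $\|m\|_{\mathcal M_A}\le1$ and $A\ge B+d+1$, then $m$ is a bounded multiple of $\sum_s\widehat{K_s}$ for such a kernel. To see this, let $G_j$ be the kernel of the smooth piece of $m$ at $|\xi|\simeq2^{-j}$. Put $G_{j,s}=\chi(2^{-s}\cdot)(G_j-c_{j,s})$, where $\chi\ge0$ is a bump in the unit ball, equal to $1$ near $0$, and $c_{j,s}$ makes the integral vanish. Then take $K_s=G_{s,s}+\sum_{j<s}(G_{j,s}-G_{j,s-1})$. By Fatou's lemma we may always assume that only finitely many scales $s$ occur.

\subsection{The model operator}

Let $u:\R^d\to\R^d$ be measurable, and let a kernel $K^Q$ of order $B$ be given for each dyadic unit cube $Q\subset\R^d$. Define
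\[
T_sf(x,y)=\int K^Q_s(t)f(x-t,y-u(x)\cdot t)\,dt\quad\text{if }u(x)\in Q,\qquad T^k=\sum_{s\ge-k}T_sS_k.
\]
Here $\sum_kS_k=\mathrm{Id}$ is a smooth Littlewood--Paley decomposition in $y$, with $|\eta|\simeq2^k$. Each $T_s$ commutes with vertical translations.

\begin{proposition}\label{model}
Let $1<p<\infty$. If $B=B(n,p)$ is large, then uniformly in $u$ and the kernels,
\[
\Big\|\Big(\sum_k|T^kf_k|^2\Big)^{1/2}\Big\|_p\lesssim\Big\|\Big(\sum_k|f_k|^2\Big)^{1/2}\Big\|_p.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}, assuming Proposition \ref{model}]
Let $u$ be bounded and $j\ge1$. Define $T_s$ as above, but with kernels of order $B+d+1$ indexed by the dyadic cubes $Q$ of side $2^{-j}$. We claim that
\begin{equation}\label{sqrt}
\Big\|\sum_sT_sf\Big\|_p\lesssim\sqrt j\,\|f\|_p.
\end{equation}
We split $\sum_{s,k}T_sS_k$ into three parts.

\emph{The part $s+k\ge j$.} The dilation $y\mapsto2^jy$ turns it into $\sum_kT^k$. Its norm is $O(1)$ by Proposition \ref{model} and Littlewood--Paley theory in $y$.

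\emph{The part $0\le s+k<j$.} By Littlewood--Paley theory and Cauchy--Schwarz in $s$, it contributes at most a multiple of
\[
\sqrt j\,\Big\|\Big(\sum_k\sum_{s\ge-k}|T_sS_kf|^2\Big)^{1/2}\Big\|_p.
\]
Fourier series on $[-2,2]^d$ give $2^{sd}K^Q_s(2^st)=\sum_{\alpha\in\Z^d}c^Q_{s,\alpha}\phi^\alpha(t)$, with $|c^Q_{s,\alpha}|\lesssim(1+|\alpha|)^{-B-d-1}$. Here $\phi^\alpha(t)=\chi_1(t)(e^{\pi i\alpha\cdot t/2}-c_\alpha)$ has integral zero, and $\chi_1$ is a bump in $\{|t|\le2\}$ equal to $1$ on the unit ball. The square function formed with the dilates of one $\phi^\alpha$ has norm $O((1+|\alpha|)^B)$, by Proposition \ref{model} with random signs in $s$. These bounds sum over $\alpha$.

\emph{The part $s+k<0$.} Its symbol is $a_{Q,u(x)}$ when $u(x)\in Q$, where
\[
a_{Q,\theta}(\xi,\eta)=\sum_s\widehat{K^Q_s}(\xi+\eta\theta)\varphi(2^s\eta),\qquad\varphi\in C^\infty_c(\R).
\]
For bounded $\theta$ and $|\alpha|\le d$, the functions $\partial_\theta^\alpha a_{Q,\theta}$ satisfy uniform Mihlin estimates on $\R^n$. There are $O(2^{jd})$ relevant cubes $Q$. Sobolev embedding in $\theta$ and \eqref{GHS} give the bound $O(\sqrt j)$. This proves \eqref{sqrt}.

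Now let $r_l=2^{-2^l}$. In each dyadic cube of side $r_l$ which meets the set of slopes, fix one slope, and let $u_l$ be the one fixed in the cube of $u$. Then $m_u=m_{u_0}+\sum_{l\ge1}(m_{u_l}-m_{u_{l-1}})$. The $l$th term is constant on dyadic cubes of side $r_l$. By \eqref{sqrt}, the operator has norm
\[
\lesssim1+\sum_{l\ge1}2^{l/2}\big(\min\{1,\Omega(\sqrt d\,r_{l-1})\}+r_{l-1}\big),
\]
which is finite by \eqref{dudley}.
\end{proof}

\section{Decomposition into trees and a localized single band estimate}\label{S3}

\begin{proposition}\label{local}
Let $\gamma>0$ be small, $B\ge1/\gamma+d+1$ and $0<\lambda\le1$. Suppose that $F,G\subset\R^n$ satisfy
\begin{equation}\label{FG}
|F\cap R_{r,\tau}(z)|\le\lambda\dens(x,r,\tau)^{-\gamma}|R_{r,\tau}(z)|\qquad(z\in G,\ r,\tau\in2^\Z).
\end{equation}
Then $\|\1_GT^k(\1_Ff)\|_2\lesssim_\gamma\lambda^{1/2-C\gamma}\|f\|_2$ for all $k$.
\end{proposition}

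By an isotropic dilation we take $k=0$, so all scales in this section are nonnegative. Note that \eqref{FG} holds for $F=G=\R^n$ and $\lambda=1$.

\subsection{Two lemmas in $\R^d$}

\begin{lemma}\label{whitney}
Let $Y\subset I_0$ and $b:Y\to\{0,\dots,s(I_0)\}$. Suppose that $|\{x\in Y\cap I:b(x)\ge s(I)\}|\le\beta|I|$ for every dyadic $I\subset I_0$ which contains $I_{b(x')}(x')$ for some $x'\in Y$. Then $|Y|\le2^d\beta|I_0|$.
\end{lemma}

\begin{proof}
Partition $I_0$ into the maximal dyadic cubes $L$ containing no $I_{b(x')}(x')$. The hypothesis applies to $\widehat L$, and every $x\in Y\cap L$ has $b(x)\ge s(\widehat L)$.
\end{proof}

For a kernel $K$, let $K^\#\varphi=\sup_J|\sum_{s\in J}K_s*\varphi|$, where $J$ ranges over intervals of integers. This operator is of weak type $(1,1)$ and is bounded on $L^q$, $1<q<\infty$, also for Hilbert space valued functions.

\begin{lemma}\label{line}
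Let $X\subset I_0$, and for $x\in X$ let $J(x)\subset[0,s(I_0)]$ be a nonempty interval of integers. Put $X_I=\{x\in X\cap I:\max J(x)\ge s(I)\}$. Let $\lambda\le v\le2$, and suppose that $\av v_{3I}|X_I|\le\beta|I|$ whenever $I_s(x')\subset I\subset I_0$ for some $x'\in X$ and $s\in J(x')$. If $|\varphi|\le v^{1/2}\phi$, then
\[
\Big\|\Big|\sum_{s\in J(x)}K_s*\varphi(x)\Big|+\max_{s\in J(x)}\av{|\varphi|}_{3I_s(x)}\Big\|_{L^2(X)}\lesssim\log^2(4/\lambda)\,\beta^{1/2-\gamma}\|\phi\|_2.
\]
\end{lemma}

\begin{proof}
We add a stopping condition to Lacey's argument \cite{La}. Put $\Lambda=\log_2(4/\lambda)$. For a dyadic cube $I$, let $O_I$ be the set where $(K^\#+\M)(\varphi\1_{3I})>C\Lambda\av{|\varphi|}_{3I}$, with $C$ such that $|O_I|\le|I|/(2\Lambda)$. The stopping children of $I$ are the maximal $I'\subset I$ for which
\[
\text{(a) } I'\subset O_I\qquad\text{or}\qquad\text{(b) }\av v_{3I'}\le\tfrac12\av v_{3I}.
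\]
Let $\mathcal S$ be the family generated from $I_0$. The cubes reached from $I$ by steps of type (b) alone, including $I$, have total measure at most $\Lambda|I|$. Their children of type (a) have total measure at most $|I|/2$. Hence $\mathcal S$ is a Carleson family with constant $2\Lambda$.

The corona of $I\in\mathcal S$ consists of the dyadic subcubes of $I$ contained in no stopping child. Each of them has a point outside $O_I$. Comparing with such a point, we see that the scales $s\in J(x)$ with $I_s(x)$ in this corona contribute $O(\Lambda\av{|\varphi|}_{3I})$ at $x$. Let $Y_I$ be the set of $x\in X$ having such a scale. Since (b) fails in the corona, Lemma \ref{whitney} gives $\av v_{3I}|Y_I|\lesssim\beta|I|$.

Let $1/q=1/2+\gamma$. By H\"older's inequality, the pairing with $g\ge0$ is bounded by a multiple of
\[
\Lambda\sum_{I\in\mathcal S}\av{|\varphi|}_{3I}\int_{Y_I}g\lesssim\Lambda\beta^{1/2-\gamma}\sum_{I\in\mathcal S}|I|\av{\phi^q}_{3I}^{1/q}\av{g^q}_I^{1/q}\lesssim\Lambda^2\beta^{1/2-\gamma}\|\phi\|_2\|g\|_2.\qedhere
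\]
\end{proof}

\subsection{Sorting by mass}

We regard functions on $\R^n$ as functions of $x$ with values in $\HH=L^2(\R)$. Fix $E\subset\R^d$ of finite measure and $g$ with $|g(x)|_\HH\le\1_E(x)$. In this section a tile is a pair $(I,\omega)$ of dyadic cubes with $\ell(I)\ell(\omega)=1$. Its $E$-density is $|E\cap I\cap u^{-1}(\omega)|/|I|$. With $c(\omega)$ the centre of $\omega$, put
\[
\mass(x,s)=\sup_{(I,\omega):\,I\supset I_s(x)}\frac{|E\cap I\cap u^{-1}(\omega)|}{|I|}\,\big(1+2^s|u(x)-c(\omega)|\big)^{-1/\gamma}.
\]
This is nonincreasing in $s$. Fix a dyadic $\mu\le1$. For $x\in E$, let $J(x)$ be the interval of scales with $\mu/2<\mass(x,s)\le\mu$, and put $J(x)=\emptyset$ off $E$. For $X\subset E$ let
\[
T_Xf(x)=\1_X(x)\sum_{s\in J(x)}T_sS_0f(x),\qquad h_\mu=T_E^*g.
\]
Then $(T^0)^*g=\sum_\mu h_\mu$.

Let $D\ge1$. If $s\in J(x')$, $2^s|u(x')-\theta|\le D$ and $I\supset I_s(x')$, then covering by $O(D^d)$ cubes $\omega$ gives
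\begin{equation}\label{thin}
|\{x\in E\cap I:|u(x)-\theta|\le D/\ell(I)\}|\lesssim D^{d+1/\gamma}\mu|I|.
\end{equation}
Let $\Theta_{\theta,I}(x)=(1+2^{\min J(x)}|u(x)-\theta|)^{-B}$ if $J(x)$ contains a scale $s\le s(I)$, and $\Theta_{\theta,I}(x)=0$ otherwise. Apply \eqref{thin} and Lemma \ref{whitney}, and sum over dyadic $D$. This gives
\begin{equation}\label{theta}
\int_{5I}\Theta_{\theta,I}\lesssim\mu|I|\qquad\text{for all $\theta$ and $I$.}
\end{equation}

Suppose $J(x)\ne\emptyset$ and let $b(x)=\max J(x)$. Choose a tile witnessing $\mass(x,b(x))>\mu/2$. The \emph{type} of $x$ is the dyadic $D$ with $D\le1+2^{b(x)}|u(x)-c(\omega)|<2D$. The tile has $E$-density greater than $\mu_D=D^{1/\gamma}\mu/2$, so $D\lesssim\mu^{-\gamma}$. If $D\ge4$, the same tile shows that $\mass(x,b(x)-1)>\mu$, so $J(x)=\{b(x)\}$.

Order tiles by $(I,\omega)\le(I',\omega')$ if $I\subset I'$ and $\omega'\subset\omega$. Assign $x$ to a tile above the chosen one which is maximal among those of $E$-density greater than $\mu_D$. The points of type $D$ assigned to one maximal tile form a \emph{tree} $\TT$. We write $X_\TT$ for this set of points, $I_\TT$ for the spatial cube of the tile, and $\theta_\TT$ for the centre of its slope cube. The sets $X_\TT$ are disjoint, and
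\begin{equation}\label{near}
|u(x)-\theta_\TT|\lesssim D2^{-b(x)},\qquad b(x)\le s(I_\TT),\qquad x\in X_\TT.
\end{equation}
The sets $E\cap I\cap u^{-1}(\omega)$ of the maximal tiles of one type are disjoint. Hence $N_D=\sum_{\TT\text{ of type }D}\1_{3I_\TT}$ satisfies $\int N_D\phi\lesssim\mu_D^{-1}\int_E\M\phi$ for $\phi\ge0$, and so
\begin{equation}\label{count}
\|N_D\|_r\lesssim_r\mu_D^{-1}|E|^{1/r},\qquad1\le r<\infty.
\end{equation}

\subsection{Tree and orthogonality estimates}

\begin{lemma}\label{tree}
Assume \eqref{FG}. A tree of type $D$ satisfies
\[
\|\1_GT_{X_\TT}(\1_Ff)\|_2\lesssim(\lambda\mu)^{-C\gamma}(\lambda\mu_D)^{1/2}\|f\|_2.
\]
\end{lemma}

\begin{proof}
Let $f$ be supported in $F$, and put $\theta=\theta_\TT$. By \eqref{near} only $O(D^d)$ kernels occur, so we may assume that there is just one. Let $\rho(y)=\frac12(1+|y|)^{-2}$. With convolutions in $y$, put
\[
f^*=\rho*|f|,\qquad v=\lambda+\rho*\1_F,\qquad\phi=(\rho*|f|^2)^{1/2}.
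\]
Then $|S_0f|\lesssim f^*\le v^{1/2}\phi$ and $\|\phi\|_2=\|f\|_2$. Restrict all functions to a plane $y=t+\theta\cdot x$. Replacing $u(x)$ by $\theta$ in $T_sS_0f$ causes an error $O(D^32^{s-b(x)}\av{f^*}_{3I_s(x)})$. We can therefore use Lemma \ref{line} with $X=\{x\in X_\TT:(x,t+\theta\cdot x)\in G\}$.

For a cube $I$ as in that lemma, write $|X_I|=\kappa|I|$. By \eqref{thin} and \eqref{near}, $\kappa\lesssim D^d\mu_D$. Let $r$ be a large dimensional multiple of $\ell(I)$. If $\kappa>0$, pigeonholing the slopes gives $x\in X_I$ with $\dens(x,r,1)\gtrsim D^{-d}\kappa$. Applying \eqref{FG} at $(x,t+\theta\cdot x)$ with $\tau=1,2,4,\dots$ yields $\av v_{3I}\lesssim D^C\lambda\kappa^{-\gamma}$. Thus Lemma \ref{line} applies with $\beta\simeq D^C\lambda\mu_D^{1-\gamma}$. Square its conclusion, integrate in $t$, and recall that $D\lesssim\mu^{-\gamma}$.
\end{proof}

\begin{lemma}\label{orth}
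We have $\|h_\mu\|_2\lesssim\mu^{1/5}|E|^{1/2}$.
\end{lemma}

\begin{proof}
All functions below have vertical frequency $|\eta|\simeq1$. Translation in $y$ by $\theta\cdot x$ multiplies their partial Fourier transforms by $e^{2\pi i\eta\theta\cdot x}$, so we can integrate by parts in $x$.

For the set $X$ of points of type at least $4$ there is one scale per point. Expanding the square and integrating by parts gives
\[
\|T_X^*g\|_2^2\lesssim\int_X2^{-db(x)}\int_{5I_{b(x)}(x)}\Theta_{u(x),I_{b(x)}(x)}(x')\,dx'\,dx\lesssim\mu|E|.
\]

Now consider trees of type $1$ or $2$. Let $h_\TT=T_{X_\TT}^*g$, and let $h_\TT^{>a}$ and $h_\TT^{\le a}$ be its parts with scales $s>a$ and $s\le a$. A tilde denotes the shear $\tilde h(x,y)=h(x,y+\theta_\TT\cdot x)$. By \eqref{theta} and \eqref{near}, the points of $X_\TT$ with a scale at most $s$ fill a proportion $O(\mu)$ of any cube of side $2^s$. In particular $|X_\TT|\lesssim\mu|I_\TT|$, and Lemma \ref{tree} with $\lambda=1$ gives $\|h_\TT\|_2\lesssim\mu^{1-C\gamma}|I_\TT|^{1/2}$. We also have
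\begin{equation}\label{cotlar}
|\partial_x^\alpha\tilde h_\TT^{>a}|_\HH\lesssim\mu2^{-a|\alpha|}\quad(1\le|\alpha|\le B),\qquad|h_\TT^{>a}|_\HH\lesssim\M(|h_\TT|_\HH)+\mu.
\end{equation}
The first bound follows by differentiating the kernels. For the second, convolve $\tilde h_\TT$ in $x$ with a bump of integral $1$ at scale $2^a$. By the first bound this changes $\tilde h_\TT^{>a}$ by $O(\mu)$. Since $\int K_s=0$, each $x'\in X_\TT$ contributes to the convolution of $\tilde h_\TT^{\le a}$ at most a multiple of
\[
2^{-ad}\sum_{s\in J(x'),\,s\le a}\big(2^{s-a}+2^s|u(x')-\theta_\TT|\big)\lesssim2^{-ad},
\]
and only within distance $O(2^a)$. So that convolution is $O(\mu)$ too.

Let $\Xi_\TT=\sum_Q(K^Q)^\#\tilde h_\TT+\M(|h_\TT|_\HH)+\mu$, where $Q$ runs over the unit cubes within distance $O(1)$ of $\theta_\TT$. We claim that
\begin{equation}\label{pair}
|\langle h_\TT,h_{\TT'}\rangle|\lesssim\int_{X_{\TT'}\cap5I_\TT}\Theta_{\theta_\TT,I_\TT}\Xi_\TT+\int_{X_\TT\cap5I_{\TT'}}\Theta_{\theta_{\TT'},I_{\TT'}}\Xi_{\TT'}.
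\end{equation}
Assume $|I_{\TT'}|\le|I_\TT|$. Let $a\le\infty$ be maximal with $2^a|\theta_\TT-\theta_{\TT'}|\le C_0$, where $C_0$ is a large dimensional constant. Write $s$ for the scales of $\TT$ and $s'$ for those of $\TT'$.

If $s'\le a$, then $2^{s'}|u(x')-\theta_\TT|\lesssim1$ for the relevant $x'\in X_{\TT'}$. Replacing $u(x')$ by $\theta_\TT$ shows that $|\sum_{s'\in J(x'),\,s'\le a}T_{s'}h_\TT(x')|_\HH\lesssim\Xi_\TT(x')$.

If $s\le a<s'$, then $2^s|u(x)-\theta_{\TT'}|\lesssim1$ for the relevant $x\in X_\TT$. By \eqref{cotlar},
\[
|T_sh_{\TT'}^{>a}(x)|_\HH\lesssim\big(2^s|u(x)-\theta_{\TT'}|+2^{s-a}\big)\Xi_{\TT'}(x),
\]
which sums to $O(\Xi_{\TT'}(x))$. In these two cases the corresponding $\Theta$ is comparable to $1$ wherever the contribution is nonzero.

If $a<s'\le s$, then $2^{s'}|u(x')-\theta_\TT|\ge1$. Integration by parts and \eqref{cotlar} give
\[
|T_{s'}h_\TT^{>s'-1}(x')|_\HH\lesssim\big(2^{s'}|u(x')-\theta_\TT|\big)^{-B}\Xi_\TT(x'),
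\]
which sums to $O(\Theta_{\theta_\TT,I_\TT}\Xi_\TT)$. The case $a<s<s'$ is symmetric. This proves \eqref{pair}.

Sum \eqref{pair} over pairs of trees, using the disjointness of the sets $X_\TT$. By Cauchy--Schwarz, \eqref{theta} and \eqref{count},
\[
\Big\|\sum_\TT h_\TT\Big\|_2^2\lesssim\sum_\TT(\mu|I_\TT|)^{1/2}\,\mu^{1-C\gamma}|I_\TT|^{1/2}\lesssim\mu^{1/2-C\gamma}|E|.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{local}}

For a tree of any type, replacing $u(x)$ by $\theta_\TT$ bounds $T_{X_\TT}$ by $O(D^C)$ maximal truncations and maximal functions. By duality, $h_\TT=T_{X_\TT}^*g$ satisfies $\|h_\TT\|_{L^8(\HH)}\lesssim D^C|I_\TT|^{1/8}$. H\"older's inequality and \eqref{count} show that $h_{\mu,D}=\sum_{\TT\text{ of type }D}h_\TT$ satisfies
\begin{equation}\label{L4}
\|h_{\mu,D}\|_{L^4(\HH)}\lesssim\mu^{-C}|E|^{1/4}.
\end{equation}
Also $h_\mu$ is supported over a set of measure $O(|E|/\mu)$. Combining these facts with Lemma \ref{orth} and summing in $\mu$, we get
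\begin{equation}\label{Lq}
\|(T^0)^*g\|_{L^q(\HH)}\lesssim|E|^{1/q}\qquad\text{for $q$ in a fixed neighbourhood of $2$.}
\end{equation}

Suppose in addition that $g$ is supported in $G$. On the set where $N_D\le(\lambda\mu)^{-\gamma}/\mu_D$, use $|h_{\mu,D}|^2\le N_D\sum|h_\TT|^2$, Lemma \ref{tree}, and the disjointness of the $X_\TT$. By \eqref{count} the complementary set has measure $O_r((\lambda\mu)^{\gamma r}|E|)$ for every $r$, and there we use \eqref{L4}. Summing in $D$, we obtain $\|\1_Fh_\mu\|_2\lesssim\lambda^{1/2}(\lambda\mu)^{-C\gamma}|E|^{1/2}$. We use this bound for $\mu\ge\lambda^3$ and Lemma \ref{orth} for $\mu<\lambda^3$. The result is
\[
\|\1_F(T^0)^*(\1_Gg)\|_2\lesssim\lambda^{1/2-C\gamma}|E|^{1/2}\qquad\text{whenever }|g|_\HH\le\1_E.
\]
By \eqref{Lq} and H\"older's inequality, the same restricted estimate, with a larger $C$, holds in $L^q(\HH)$ for $q=2\pm\gamma$. Marcinkiewicz interpolation and duality finish the proof.\qed

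\section{The maximal estimate}\label{S4}

This section proves Theorem \ref{max}. It does not depend on Section \ref{S3}.

\subsection{A dual formulation}

Let $\Phi$ be the tenfold convolution power of $\1_{[-1/2,1/2]}$. Let $\Phi_k$ denote convolution in $y$ with $2^k\Phi(2^k\cdot)$, and put $\Phi_{-\infty}=0$. We have $\widehat\Phi(\eta)-\widehat\Phi(2\eta)=\widehat\Phi(\eta)(1-\cos^{10}\pi\eta)$. By the Fej\'er--Riesz lemma this equals $|\widehat\psi(\eta)|^2$ for a real $\psi\in C_c^3$ of integral zero. If $\Delta_k$ is convolution with $2^k\psi(2^k\cdot)$, then
\begin{equation}\label{tele}
\sum_{k_-<k\le k_+}\Delta_k^*\Delta_k=\Phi_{k_+}-\Phi_{k_-}.
\end{equation}
Put $\Delta_k^\sharp g(y)=\sup_{|h|\le d2^{-k}}2^{-k}|\partial_y\Delta_kg(y+h)|$. By the Sobolev and Plancherel theorems, $\sum_k\|\Delta_k^\sharp g\|_2^2\lesssim\|g\|_2^2$.

Fix a dyadic grid for $x$, another for the slopes, and a large integer $S$. No constant will depend on these choices. A tile of scale $s$ and frequency $k$, where $|s|\le S$ and $k\le S$, is a pair $P=(I,\omega)$ with $\ell(I)=2^s$ and $\ell(\omega)=2^{-s-k}$. Put $I_P=I$, $E_P=I\cap u^{-1}(\omega)$ and $\nu(P)=|E_P|/|I|$. Let $P_{s,k}(x)$ be the tile of scale $s$ and frequency $k$ with $x\in E_P$. Its density $\nu$ is nonincreasing in $k$. Let $k(x,s)$ be the largest $k$ for which this density is at least $\delta$, or $-\infty$ if there is none. Define
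\[
A_sf(x,y)=\frac1{|I_s(x)|}\int_{I_s(x)}f(x',y+u(x)\cdot(x'-x))\,dx',\qquad\mathcal N_\delta f=\max_s\Phi_{k(x,s)}A_s|f|.
\]
Every ball lies in a cube of comparable size from one of $3^d$ grids. Also $\Phi_k\lesssim\Phi_{k-2}\Phi_{k'}$, as kernels, when $k\le k'$. So in the limit $S\to\infty$, $\mathcal K_\delta$ is dominated by finitely many operators $\M_y\mathcal N_{c\delta}$, with $c=c(n)>0$.

\begin{proposition}\label{key}
Let $0<\gamma<1$ and $|G|<\infty$. Let $g_s\ge0$ satisfy $\sum_sg_s\le\1_G$, and put $H=\sum_sA_s^*\Phi_{k(\cdot,s)}g_s$. If $c=c(n)$ is small and $\mathcal K_{c\delta}(\M_y\1_F)\le\lambda$ on $G$, then
\[
\int_FH^2\lesssim\lambda^{1-\gamma}\delta^{-6\gamma}|G|.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{max}]
Suppose the theorem holds with exponent $q$, as it does for $q=\infty$. Let $|F|<\infty$ and $G_0=\{\mathcal N_\delta\1_F>\alpha\}$. For $\lambda$ a large multiple of $\delta^{-\gamma}(|F|/|G_0|)^{1/q}$, the set $G=G_0\cap\{\mathcal K_{c\delta}\M_y\1_F\le\lambda\}$ has measure at least $|G_0|/2$. Partition $G$ according to the maximizing scale, and let $g_s$ be the indicators of the parts. Then
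\[
\alpha|G|\le\int_FH\lesssim\delta^{-4\gamma}|G|\,(|F|/|G|)^{\frac12+\frac{1-\gamma}{2q}}.
\]
This is a restricted weak type estimate for $\mathcal N_\delta$. Interpolating with $L^\infty$ and taking $\gamma$ small gives the theorem whenever $\frac1p<\frac12+\frac1{2q}$. Iteration reaches every $p>1$.
\end{proof}

We turn to Proposition \ref{key}. Let $\mathsf N$ be the best constant in $\|H\|_2\le\mathsf N|G|^{1/2}$, over all choices of $G$ and $g_s$. It is finite, since there are finitely many scales and each $A_s$ is a contraction on $L^2$.

\subsection{Clusters}

Fix $\mu=(5/4)^i\delta\le1$, where $i\ge0$. We call a tile $P=(I,\omega)$
\begin{itemize}
\item \emph{core} if $\mu\le\nu(P)<\frac54\mu$;
\item \emph{low} if $\nu(P)<\frac45\mu$;
\item \emph{live} if it is not low, $\nu(I,\widehat\omega)\le\frac32\mu$, and $s(I)>-S$.
\end{itemize}
The \emph{successors} of a live tile are the tiles $(I',\widehat\omega)$ with $I'$ a child of $I$. They have the same frequency. Since $2\cdot\frac45>\frac32$, a tile has at most one predecessor.

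A \emph{cluster} $\CC$ consists of a \emph{root}, which is a core tile with no core ancestor, and all its descendants. Clusters are disjoint and cover the core tiles. The \emph{leaves} of $\CC$ are its tiles that are not live. Their cubes partition the root cube $I_\CC$. Every tile of $\CC$ is determined by its cube and has density $O(\mu)$. The centre $\theta_\CC$ of the slope cube of the root lies in all slope cubes of $\CC$.

\begin{lemma}\label{pack}
The clusters of one frequency satisfy $\sum_{I_\CC\subset I_0}|I_\CC|\lesssim|I_0|/\mu$ for each dyadic cube $I_0$.
\end{lemma}

\begin{proof}
Let $\phi(t)=t/(t+\mu)$, which is concave and subadditive. For each pair $(I,\widehat\omega)$ arising from a tile of this frequency, consider the two nonnegative quantities
\[
|I|\Big(\sum_{\omega'\text{ child of }\widehat\omega}\phi(\nu(I,\omega'))-\phi(\nu(I,\widehat\omega))\Big),\qquad|I|\phi(\nu(I,\widehat\omega))-\sum_{I'\text{ child of }I}|I'|\phi(\nu(I',\widehat\omega)).
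\]
Their total over all $I\subset I_0$ telescopes and is at most $|I_0|/\mu$. For a tile $P=(I,\omega)$ that is not low, the first is $\gtrsim|I|\min(1,e_P/\mu)$, where $e_P=\nu(I,\widehat\omega)-\nu(P)$. For a live tile, the second is $\gtrsim\mu^{-2}\sum_{I'}|I'|(\nu(I',\widehat\omega)-\nu(I,\widehat\omega))^2$.

From the root of a cluster to a leaf, the density changes by the sum of the $e_P$ over the live tiles on the way, plus a martingale $m$. The differences of $m$ are those in the second bound. On a leaf of scale greater than $-S$, the definitions force $|m|+\sum e_P\ge\mu/5$, where the sum now includes the leaf unless it is low. Hence $1\lesssim m^2/\mu^2+\sum\min(1,e_P/\mu)$ there. Integrating bounds the total measure of these leaves by $O(|I_0|/\mu)$.

A leaf of scale $-S$ is core or has a live predecessor. So only $O(1/\mu)$ of these lie over any point.
\end{proof}

Fix $x$, and abbreviate $P_{s,k}(x)$ to $(s,k)$. For $s\ge s'$, let $\mathsf K_x(s,s')=\mathsf K_x(s',s)$ be the set of $k$ for which $(s,k)$ and $(s',k)$ are core tiles of one cluster. This means that both are core and that $(t,k)$ is live for $s'<t\le s$. By monotonicity of the density, $\mathsf K_x(s,s')$ is an interval.

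Its lower end is imposed by the upper bounds on the densities. Thus, if the interval is nonempty, it has the form $(\kappa_x(s,s'),k_+]$, where
\begin{equation}\label{ultra}
\kappa_x(s,s')=\kappa_x(s',s)=\max\Big\{\alpha_s,\ \alpha_{s'},\ \max_{s'<t\le s}\beta_t\Big\}.
\end{equation}
Here $\alpha_t$ is the largest $k\le S$ with $\nu(P_{t,k}(x))\ge\frac54\mu$, and $\beta_t$ is the largest with $\nu(P_{t,k-1}(x))>\frac32\mu$. Either may be $-\infty$.

\subsection{Reduction to two quadratic forms}

Let $a_P$, $P\in\CC$, be real functions on $\R^d$ supported in $I_P$, and let $a=\sum a_P$. With $L$ running over the leaf cubes of $\CC$, put
\[
\mathsf D=\sum_L|L|\av a_L^2,\qquad\mathsf F=\sum_{P,P'}|I_P\cap I_{P'}|\av{a_P}_{I_P\cap I_{P'}}\av{a_{P'}}_{I_P\cap I_{P'}}.
\]

\begin{lemma}\label{mart}
Let $v\ge0$. Suppose that $\av v_I\le\lambda$ whenever $I\subset I_P$ is a cube of $\CC$ on which $a_P$ is not identically zero. Then $h=\sum_P\av{a_P}_{I_P}\1_{I_P}$ satisfies
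\[
\sum_L|L|\av h_L^2\av v_L^{1-\gamma}\lesssim\lambda^{1-\gamma}(2\mathsf D-\mathsf F).
\]
\end{lemma}

\begin{proof}
Let $\mathbb E_{\rm leaf}$ denote averaging over the leaf cubes. Then
\[
h=\mathbb E_{\rm leaf}a-m,\qquad m=\sum_P\big(\mathbb E_{\rm leaf}a_P-\av{a_P}_{I_P}\1_{I_P}\big),
\]
and expanding the square gives $\|m\|_2^2=\mathsf D-\mathsf F$. The term $\mathbb E_{\rm leaf}a$ contributes at most $\lambda^{1-\gamma}\mathsf D$. The function $m$ has mean zero, and its martingale difference on $I$ vanishes unless $\av v_I\le\lambda$.

It remains to sum over the live tiles a one-step inequality of Chang--Wilson--Wolff type \cite{CWW}. Let $\mathbb E$ be the average over the children of a cube. Suppose $\mathbb E\xi=0$, $V\ge0$ and $\mathbb EV=V_0$, so that $V\le2^dV_0$. Then for real $m_0$,
\[
\mathbb E\,(m_0+\xi)^2V^{1-\gamma}\le m_0^2V_0^{1-\gamma}+C_\gamma V_0^{1-\gamma}\,\mathbb E\xi^2.
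\]
To check this, take $V_0=1$. We have $\mathbb EV^{1-\gamma}\le1-c_\gamma\mathbb E(V-1)^2$, and this gain absorbs the cross term, which is at most $2|m_0|\,\mathbb E|\xi||V-1|$.
\end{proof}

For a cluster of frequency $k$, put $h_\CC=\sum_{P\in\CC\text{ core}}A_s^*(\1_{E_P}\Delta_kg_s)$, where $s$ is the scale of $P$. Let $h_k$ be the sum of the $h_\CC$ of frequency $k$, and let $H_\mu=\sum_k\Delta_k^*h_k$. By \eqref{tele}, $H=\sum_\mu H_\mu$.

The weight $w=(\M_y\1_F)^{1-\gamma}$ is in $A_1$ in $y$, uniformly over those $x$ for which it is not zero. Use duality, the inequality $\Phi_kw\cdot\Phi_k(w^{-1})\ge1$, and the bound for the area integral on $L^2(w^{-1})$. With Jensen's inequality this gives
\begin{equation}\label{LP}
\int_FH_\mu^2\lesssim\sum_k\int h_k^2\,\Phi_kw\le\sum_k\int h_k^2\,v_k^{1-\gamma},\qquad v_k=\Phi_k\M_y\1_F.
\end{equation}

Fix $k$. For $x$ in a leaf cube $L$ of $\CC$, let $i_\CC(x)$ be the number of clusters of frequency $k$ having a leaf cube $L'$ with $x\in L'\subset L$. Ordering the leaves over $x$ by size shows that $\sum_\CC i_\CC(x)^{-1-\gamma}\lesssim1$. Hence
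\[
h_k^2\lesssim\sum_\CC i_\CC^{1+\gamma}h_\CC^2.
\]
Each cluster counted by $i_\CC$ has either its root cube in $L$ or a live tile over $\widehat L$. There are $O(1/\mu)$ of the second kind. Lemma \ref{pack} and the John--Nirenberg inequality give $\av{i_\CC^r}_L\lesssim_r\mu^{-r}$ for all $r$. So for any $v\ge0$,
\begin{equation}\label{order}
\av{i_\CC^{1+\gamma}v^{1-\gamma}}_L\lesssim\mu^{-1-\gamma}\av v_L^{1-\gamma}.
\end{equation}

Restrict to a plane $y=t+\theta\cdot x$, where $\theta=\theta_\CC$. For core $P\in\CC$ of scale $s$, put
\[
a_P=\1_{E_P}\Delta_kg_s,\qquad a_P'=\1_{E_P}2^{s+k}|u-\theta|\,\Delta_k^\sharp g_s,
\]
and put $a_P=a_P'=0$ for the other tiles. By the mean value theorem,
\[
|h_\CC|\lesssim\Big|\sum_P\av{a_P}_{I_P}\1_{I_P}\Big|+\sum_P\av{a'_P}_{I_P}\1_{I_P}.
\]
Both sums are constant on leaf cubes.

Both families satisfy the hypothesis of Lemma \ref{mart} with $v=v_k$ and a multiple of $\lambda$. Indeed, suppose $a_P(x)$ or $a_P'(x)$ is nonzero and $x\in I\subset I_P$. Then some $z=(x,y)\in G$ lies within vertical distance $O(2^{-k})$ of the plane. The tile of $\CC$ over $I$ is $P_{s(I),k}(x)$, and it equals $P$ or has a live predecessor. So the portion of the plane over $I$, thickened by $O(2^{-k})$, lies in a comparable plate centred at $z$ of density at least $c\delta$.

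For the family $a_P'$ we have $\mathsf F\ge0$. On a leaf cube $L$ these functions are supported in a set of measure $O(\mu|L|)$. The factors $2^{s+k}|u(x)-\theta|$ form a bounded geometric sequence. Thus $\mathsf D\lesssim\mu\sum_P\int_{E_P}(\Delta_k^\sharp g_s)^2\,dx$ for this family. Integrated in $t$ and summed over all clusters and frequencies, this is $O(\mu|G|)$.

Let $\mathsf D_\CC$ and $\mathsf F_\CC$ be the integrals in $t$ of the forms of the family $a_P$. From \eqref{LP}, \eqref{order} and Lemma \ref{mart} we conclude that
\begin{equation}\label{forms}
\int_FH_\mu^2\lesssim\lambda^{1-\gamma}\mu^{-1-\gamma}\Big(\mu|G|+\sum_\CC(2\mathsf D_\CC-\mathsf F_\CC)\Big).
\end{equation}
From now on $\sum_\CC$ runs over the clusters of all frequencies.

\subsection{The first form}

\begin{lemma}\label{diag}
We have $\sum_\CC\mathsf D_\CC\lesssim\mu^{1-\gamma}|G|$.
\end{lemma}

\begin{proof}
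Given a tile $P$ and $x\in I_P$, define a path starting at $P$. From a live tile, move to the successor over $x$. From a low tile $(I,\omega)$, move to $(I,\widehat\omega)$, which lowers the frequency by one. At any other tile, stop. Let $r(P,x)$ be the number of frequencies at which the path meets a tile of density at least $\mu$.

Start from a live tile $(I,\omega)$ of density at least $\mu$, and follow successors until they are no longer live. The densities of the tiles reached are $O(\mu)$, and their average over $I$ is at least $\mu$. Hence those that are not low cover a fixed proportion $c_0$ of $I$, and there the path stops. Iterating, we get
\begin{equation}\label{tail}
|\{x\in I_P:r(P,x)>l\}|\le(1-c_0)^l|I_P|.
\end{equation}

Fix $x$ and write $r(s,k)=r(P_{s,k}(x),x)$. Suppose that $(s,k)$ and $(s,k+1)$ are core. We claim that
\begin{equation}\label{mono}
r(s,k+1)\ge r(s,k),
\end{equation}
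and that the inequality is strict if there is $s'<s$ such that $(s',k+1)$ is core, $k\in\mathsf K_x(s,s')$ and $k+1\notin\mathsf K_x(s,s')$.

Let $(t,k)$ and $(t_1,k+1)$ be the leaves over $x$ below the two tiles. If $t_1>t$, then $(t_1,k)$ is live, so $(t_1,k+1)$ can fail to be live only by being low. The path from $(s,k+1)$ then moves to $(t_1,k)$ and joins the path from $(s,k)$. The same happens if $t_1=t$ and $(t,k)$ is low. Now if $r(s,k)>1$, then $(t,k)$ is low, which forces $t_1\ge t$. So the paths join, and \eqref{mono} follows. If there is $s'$ as above, then $t_1>s'\ge t$. The path from $(s,k+1)$ then passes through the core tile $(s',k)$, so the inequality is strict. This proves the claim.

The value $r(s,k)$ is the same for all core tiles $(s,k)$ in one cluster $\CC$. Call it $r_\CC(x)$. It is at most $1+r(P,x)$, where $P$ is the leaf over $x$. On the cube of this leaf, $a=\sum a_{P'}$ is supported in $E_P$, and $|E_P|\lesssim\mu|I_P|$. By Cauchy--Schwarz and \eqref{tail},
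\[
\mathsf D_\CC\lesssim\mu^{1-\gamma}\int r_\CC(x)^{-2}\Big\|\sum_{s:\,(s,k)\in\CC\text{ core}}\Delta_kg_s(x,\cdot)\Big\|_2^2\,dx.
\]
Fix $x$ and $l\ge1$. The sum of these squared norms over the clusters with $r_\CC(x)=l$ is
\[
\sum_{s,s'}\ \sum_{k\in\mathsf K_x(s,s'),\ r(s,k)=l}\langle\Delta_kg_s,\Delta_kg_{s'}\rangle.
\]
By \eqref{mono}, the $k$ for which $(s,k)$ is core and $r(s,k)=l$ form an interval. Let $k_l(s)$ be its upper end, or $-\infty$ if it is empty. The inner sum also runs over an interval. By the strictness in \eqref{mono}, the upper end of that interval is $k_l(s)$ or $k_l(s')$. Use \eqref{tele} and discard the negative term. Since $\sum g_s\le1$, the double sum is at most
\[
2\sum_{s,s'}\langle\Phi_{k_l(s)}g_s,g_{s'}\rangle\le2\sum_s\|g_s(x,\cdot)\|_1.
\]
Multiply by $l^{-2}$, sum in $l$, and integrate in $x$.
\end{proof}

\subsection{The second form}

\begin{lemma}\label{Z}
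Let $\kappa$ be a symmetric function of two finite indices, with values in $\Z\cup\{-\infty\}$, such that $\kappa(s,s'')\le\max\{\kappa(s,s'),\kappa(s',s'')\}$. Then for $1<q<\infty$, uniformly in $\kappa$,
\[
\Big\|\max_{s'}\Big|\sum_s\Phi_{\kappa(s,s')}f_s\Big|\Big\|_{L^q(\R)}\lesssim_q\Big\|\sum_s|f_s|\Big\|_{L^q(\R)}.
\]
\end{lemma}

\begin{proof}
For each $k$, the relation $\kappa(s,s')<k$ is symmetric and transitive, so its matrix is positive semidefinite. Since $\mathrm{Id}-\Phi_\kappa=\sum_{k>\kappa}\Delta_k^*\Delta_k$, it follows that
\[
\sum_{s,s'}\langle\Phi_{\kappa(s,s')}c_s,c_{s'}\rangle\le\Big\|\sum_sc_s\Big\|_2^2.
\]
Take $c_s=|f_s|+|f_s'|$. As $\Phi\ge0$, duality gives the case $q=2$. The kernel of the operator has values in $\mathcal L(\ell^1,\ell^\infty)$, and its derivative has norm at most $\sup_k4^k|\Phi'(2^ky)|\lesssim y^{-2}$. Vector-valued Calder\'on--Zygmund theory gives the other exponents.
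\end{proof}

\begin{lemma}\label{cross}
We have $-\sum_\CC\mathsf F_\CC\lesssim\mu^{1-\gamma}(1+\mathsf N)^\gamma|G|$.
\end{lemma}

\begin{proof}
The terms with $P=P'$ are nonnegative and may be dropped. The other terms of $\sum_\CC\mathsf F_\CC$ add up to
\[
2\sum_{s>s'}\int\frac1{|I_{s'}(x)|}\int_{I_{s'}(x)}\sum_k\int\Delta_kg_s(x,y)\,\Delta_kg_{s'}(x',y+\theta_\CC\cdot(x'-x))\,dy\,dx'\,dx.
\]
Here $k\in\mathsf K_x(s,s')$, $P_{s',k}(x')=P_{s',k}(x)$, and $\CC$ is the cluster of this tile.

We have $|u(x)-\theta_\CC|\lesssim2^{-s-k}$. So replacing $\theta_\CC$ by $u(x)$ changes the inner integral by
\[
O\big(2^{s'-s}\|\Delta_kg_s(x,\cdot)\|_2\|\Delta_k^\sharp g_{s'}(x',\cdot)\|_2\big).
\]
The points $x$ and $x'$ share a core tile, so by Schur's test these errors total $O(\mu|G|)$.

After the replacement the translation does not depend on $k$. The range of $k$ is empty or of the form $(\kappa,k_+]$, with $\kappa=\kappa_x(s,s')$. Use \eqref{tele}, and this time discard the positive term. If the range is nonempty, then $\kappa<k(x',s')$ and $2^{s'}|u(x)-u(x')|\lesssim2^{-\kappa}$. So for a dimensional integer $C_1$,
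\[
\Phi_\kappa g_{s'}(x',y+u(x)\cdot(x'-x))\lesssim\Phi_{\kappa-C_1}\Phi_{k(x',s')}g_{s'}(x',y+u(x')\cdot(x'-x)).
\]
It follows that $-\sum_\CC\mathsf F_\CC\lesssim\mu|G|+\int bZ$, where $Z=\max_{s'}\sum_s\Phi_{\kappa_x(s,s')-C_1}g_s$ and
\[
b(x,y)=\sum_{s'}\frac1{|I_{s'}(x)|}\int\Phi_{k(x',s')}g_{s'}(x',y+u(x')\cdot(x'-x))\,dx'.
\]
The last integral is over those $x'$ which share with $x$ a core tile of scale $s'$.

We have $b\le H$. For given $x'$ and $s'$, the sets $E_P$ of the core tiles $P_{s',k}(x')$ are nested, so their union has measure at most $\frac54\mu2^{s'd}$. Hence $\|b\|_1\lesssim\mu|G|$. By \eqref{ultra} and Lemma \ref{Z}, $\|Z\|_q\lesssim|G|^{1/q}$ for $q=2/\gamma$. Therefore
\[
\int bZ\le\|b\|_1^{1-\gamma}\|b\|_2^\gamma\|Z\|_q\lesssim\mu^{1-\gamma}\mathsf N^\gamma|G|.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{key}}

Insert Lemmas \ref{diag} and \ref{cross} into \eqref{forms}. There are $O(\log(2/\delta))$ values of $\mu$, all at least $\delta$, so
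\[
\int_FH^2\lesssim\lambda^{1-\gamma}\delta^{-3\gamma}(1+\mathsf N)^\gamma|G|.
\]
The choice $F=\R^n$, $\lambda=1$ gives $\mathsf N^2\lesssim\delta^{-3\gamma}(1+\mathsf N)^\gamma$. Since $\mathsf N$ is finite, $\mathsf N\lesssim\delta^{-3\gamma}$. Substituting this proves the proposition.\qed

\section{Summing over the frequency bands}\label{S5}

We now prove Proposition \ref{model}.

\subsection{The case $p<2$}

Let $\sum_k|f_k|^2\le\1_F$, and let $G_0$ have finite positive measure. Put $\lambda=\min\{1,C_\gamma(|F|/|G_0|)^{1-\gamma}\}$. If $\lambda=1$, let $G=G_0$. Otherwise let
\[
G=G_0\setminus\bigcup_{i\ge0}\{\mathcal K_{2^{-i}}\1_F>\tfrac12\lambda2^{\gamma i}\}.
\]
Apply Theorem \ref{max} with exponent $1/(1-\gamma)$ and loss $2^{\gamma i/2}$. It shows that $|G|\ge|G_0|/2$ if $C_\gamma$ is large. In both cases \eqref{FG} holds. By Cauchy--Schwarz and Proposition \ref{local},
\[
\int_G\Big(\sum_k|T^kf_k|^2\Big)^{1/2}\lesssim\lambda^{1/2-C\gamma}|F|^{1/2}|G_0|^{1/2}\lesssim|F|^{1/p_0}|G_0|^{1-1/p_0},
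\]
where $1/p_0=\frac12+(1-\gamma)(\frac12-C\gamma)$. This is the restricted weak type estimate at $p_0$, and $p_0\to1$ as $\gamma\to0$. Proposition \ref{local} with $\lambda=1$ gives the $L^2$ bound. Interpolation for $\ell^2$-valued functions covers $1<p\le2$.

\subsection{The case $p>2$}

We use the following case of \cite[Theorem 1]{FA}. Suppose all $K^Q$ equal one kernel $K$ of order $B(n,p)$, that $|u|\le C_2$, and that $\widehat f$ is supported in $\{|\xi|\le C_2|\eta|\}$. Then
\begin{equation}\label{FA}
\Big\|\sum_sT_sf\Big\|_p\lesssim_{C_2}\|f\|_p,\qquad2\le p<\infty.
\end{equation}
Indeed, the family $m_\sigma=\sum_s\widehat{K_s}\circ L_u^{-1}$, smoothly cut off for large $u$, is Lipschitz in $\sigma$. For small $\varepsilon$ the cutoff of \cite{FA} equals $1$ on the upper half of the cone. Complex conjugation gives the lower half. Being linear, \eqref{FA} extends to $\ell^2$-valued functions.

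Let $\Gamma_Q$ be the multiplier $\chi(\xi/\eta+c(Q))$, where $\chi$ is a bump whose integer translates sum to $1$. Put
\[
\mathsf a_Q=\Big\|\Big(\sum_k|\Gamma_QS_kf_k|^2\Big)^{1/2}\Big\|_p.
\]
After the shear of slope $c(Q)$, the map $(f_k)\mapsto(\Gamma_QS_kf_k)$ is a fixed $\ell^2$-valued Calder\'on--Zygmund operator. Compose it with the sheared sharp maximal function. The resulting family, indexed by $Q$, maps $L^\infty(\ell^2)$ to $\ell^\infty(L^\infty)$. By Plancherel's theorem it maps $L^2(\ell^2)$ to $\ell^2(L^2)$. Interpolation gives
\begin{equation}\label{lp}
\sum_Q\mathsf a_Q^p\lesssim\Big\|\Big(\sum_k|f_k|^2\Big)^{1/2}\Big\|_p^p.
\end{equation}
We claim that
\begin{equation}\label{QQ}
\Big\|\1_{\{u\in Q\}}\Big(\sum_k|T^k\Gamma_{Q'}f_k|^2\Big)^{1/2}\Big\|_p\lesssim(1+|c(Q)-c(Q')|)^{-d-1}\mathsf a_{Q'}.
\end{equation}
Shear so that $c(Q')=0$. Then $F_k=\Gamma_{Q'}S_kf_k$ has spectrum in $\{|\xi|\lesssim|\eta|\simeq2^k\}$. If $|c(Q)|$ is large, then $|\xi+\eta u|\simeq2^k|c(Q)|$ there for $u\in Q$. Estimating $n+1$ derivatives of the symbol gives
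\[
|T_sF_k|\lesssim(2^{s+k}|c(Q)|)^{n+1-B}\M F_k,\qquad s\ge-k.
\]
If $|c(Q)|$ is bounded, we use \eqref{FA} together with $|T_sF_k|\lesssim2^{s+k}\M F_k$ for $s<-k$. In both cases the Fefferman--Stein inequality gives \eqref{QQ}.

The sets $\{u\in Q\}$ are disjoint. So \eqref{QQ}, Young's inequality on $\Z^d$ and \eqref{lp} prove Proposition \ref{model}. This completes the proof of Theorem \ref{main}.

\section{On the necessity of the regularity assumption}\label{S6}

We prove Theorem \ref{sharp}. As in \cite{CGHS}, the test functions are lacunary sums. Here the sign patterns are indexed by a tree, so that the contributions of all scales of $\Omega$ add up.

We may assume that $\Omega\le1$. We may also assume that $\Omega(0+)=0$, since otherwise we can replace $\Omega$ by a small multiple of $\log^{-1/2}(e+1/t)$. Put $r_l=2^{-2^l}$ and $a_l=\Omega(r_l)-\Omega(r_{l+1})$. Since $\Omega(r_l)=\sum_{j\ge l}a_j$, the failure of \eqref{dudley} means that $\sum_l2^{l/2}a_l=\infty$.

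Let $N_l=r_l^{-1/4}$. To a sequence $\mathbf i=(i_l)_{l\ge l_0}$ of integers $0\le i_l<N_l$, associate the hyperplane $\sigma_{\mathbf i}$ of slope $8\sum_li_lr_l\,e_1$. If $l_0$ is large, these hyperplanes form a subset $\Sigma$ of $\Sigma_{1-\varepsilon}$, and two sequences which first differ at $l$ give hyperplanes at distance at least $r_l$. Write $\mathbf i|l=(i_{l_0},\dots,i_l)$.

Fix $L\ge l_0$, and let $W$ be the finite set of words $\mathbf i|l$ with $l\le L$. Choose $\epsilon_1,\dots,\epsilon_N\in\{\pm1\}^W$ so that every pattern occurs equally often. For positive integers $\lambda_1<\dots<\lambda_N$, put
\[
X_w(t)=N^{-1/2}\sum_{j\le N}\epsilon_j(w)\cos(2\pi\lambda_jt),\qquad t\in[0,1],\ w\in W.
\]
Let first the ratios $\lambda_{j+1}/\lambda_j$, and then $N$, tend to infinity. By equidistribution and the central limit theorem, the $X_w$ converge jointly in law to independent centred Gaussians of variance $1/2$. The expected maximum of $N_l$ such Gaussians is comparable to $2^{l/2}$. Choosing $i_{l_0},i_{l_0+1},\dots$ greedily, we can therefore fix the parameters so that
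\begin{equation}\label{big}
\int_0^1\max_{\mathbf i}\Big|\sum_{l=l_0}^La_lX_{\mathbf i|l}(t)\Big|\,dt\gtrsim\sum_{l=l_0}^L2^{l/2}a_l.
\end{equation}
Do this for every $L$, marking the parameters with a superscript $L$. We take all the $\lambda_j^L$ large, with any two differing by a factor of at least $100$.

Let $\chi$ be a bump supported in $[1/4,4]$ and equal to $1$ on $[1/2,2]$. Define
\[
m_{\sigma_{\mathbf i}}(\xi)=c\sum_L\sum_j\Big(\sum_{l=l_0}^La_l\,\epsilon^L_j(\mathbf i|l)\Big)\chi(|\xi|/\lambda^L_j).
\]
If two sequences first differ at $l$, the coefficients in parentheses differ by at most $2\Omega(r_l)$. So \eqref{fam} holds for small $c=c(n,A)$.

Let $\phi$ be a Schwartz function on $\R^n$ with compact Fourier support and $|\phi|\ge1$ on $[0,1]^n$. Put
\[
f_L(z)=\phi(z-Le_1)\,(N^L)^{-1/2}\sum_j\cos(2\pi\lambda^L_jx_1).
\]
By Zygmund's inequality for lacunary series, $\|f_L\|_p\lesssim_p1$. The slopes are small, so $m_{\sigma_{\mathbf i}}(V\Pi_{\sigma_{\mathbf i}}\zeta)$ is constant on the spectrum of each summand of $f_L$. This multiplier therefore sends $f_L$ to $c\,\phi(z-Le_1)\sum_{l\le L}a_lX^L_{\mathbf i|l}(x_1)$.

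For $x_1\in[L,L+1)$, let $\sigma(x)=\sigma_{\mathbf i}$, where $\mathbf i$ attains the maximum in \eqref{big} at $x_1-L$. Let $\sigma$ be constant for $x_1<l_0$. Then
\[
\|T_{\mathscr M,\sigma(\cdot)}f_L\|_p\gtrsim\sum_{l=l_0}^L2^{l/2}a_l\longrightarrow\infty,
\]
which proves Theorem \ref{sharp}.\qed

\end{document}
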